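\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}

\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\newcommand{\de}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{deff}[teo]{Definition}

\title[Universality of isolated singularities]{Topological universality of isolated singularities for the Alt-Caffarelli functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

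\begin{document}

\begin{abstract}
We prove that, for every finite simplicial complex $K$, there is a one-homogeneous minimizer of the Alt-Caffarelli functional with an isolated singularity such that an iterated suspension of $K$ is a homotopy retract of the link of its zero set. We prove the same statement for area-minimizing hypercones. In particular, every finitely generated abelian group is a direct summand of a homology group of the link of a minimizing cone of either kind. The cones are obtained in high dimension by perturbing the zero sets of cubic forms. The central limit theorem reduces their existence to that of nondegenerate critical points of an explicit quartic function on the space of cubics, and we construct such critical points with prescribed topology.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that the isolated singularities of minimizers of the Alt-Caffarelli functional are \emph{topologically universal}: up to suspension, they contain every finite homotopy type. The functional in question is
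$$
\mathcal E(u)=\int_D|\nabla u|^2\,dx+\big|\{u>0\}\cap D\big|\,,\qquad u\in H^1(D;\R^+),\quad D\subset\R^d .
$$
Its minimizers are harmonic in $\{u>0\}$ and satisfy $|\nabla u|=1$ on $\de\{u>0\}$ in a weak sense \cite{AC}. By the monotonicity formula of Weiss \cite{We}, their blow-ups are \emph{minimizing cones}, that is, nonzero $1$-homogeneous functions $b$ which minimize $\mathcal E$ in every ball. We say that $b$ has an \emph{isolated singularity} if it is not a half-space solution and $\{b>0\}\cap\de B_1$ is a smooth domain. The \emph{link} of a conical set is its intersection with $\de B_1$.

Singular minimizing cones exist exactly when $d\ge7$ \cite{CJK,JS,OAI,DJ}. Engelstein, Spolaor and Velichkov \cite{ESV} proved that a blow-up with an isolated singularity is unique, and that the free boundary is a $C^{1,\log}$ graph over it (see \cite{CV1} for non-minimizing solutions). The local structure at such a point is thus that of the cone, and the remaining question is which cones occur.

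When \cite{ESV} was written, the only examples were the axially symmetric cones of De Silva and Jerison \cite{DJ}. Firester, Tsiamis and Wang \cite{FTW} have since found minimizing cones with bi-orthogonal symmetry, and Carducci and Velichkov \cite{CV2} one built on the Cartan cubic in $\R^{26}$. Further homogeneous solutions are constructed in \cite{HKM,FTZ}; see also the survey \cite{FR}. In all these minimizing examples the link of the free boundary consists of one or two isoparametric hypersurfaces, and such a hypersurface has total Betti number at most $12$ \cite{Mu}. Our main theorem shows that the general situation is very different. We write $\mathrm S^rK$ for the $r$-fold suspension of $K$. We call $A$ a \emph{homotopy retract} of $X$ if there are maps $A\to X\to A$ whose composition is homotopic to the identity.

\begin{theo}[Universality of minimizing cones]\label{t:main}
Let $K$ be a nonempty finite simplicial complex. There are $m,n_0\in\mathbb N$ such that, in every dimension $d=mn$ with $n\ge n_0$, there is a minimizing cone $b$ with an isolated singularity for which $\mathrm S^rK$ is a homotopy retract of $\{b=0\}\cap\de B_1$, for some $r$. In particular, for every $j$,
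$$
\widetilde H_j(K;\mathbb Z)\quad\text{is a direct summand of}\quad H_{j+r}\big(\de\{b>0\}\cap\de B_1;\mathbb Z\big).
$$
\end{theo}

The proof also applies to the area functional.

\begin{theo}[Universality of area-minimizing hypercones]\label{t:area}
Let $K$ be a nonempty finite simplicial complex. There are $m,n_0\in\mathbb N$ such that, in every dimension $d=mn$ with $n\ge n_0$, there is a perimeter-minimizing cone $E\subset\R^d$, with $\de E$ smooth away from the origin, for which $\mathrm S^rK$ is a homotopy retract of $E\cap\de B_1$, for some $r$. In particular, $\widetilde H_j(K;\mathbb Z)$ is a direct summand of $H_{j+r}(\de E\cap\de B_1;\mathbb Z)$ for every $j$.
\end{theo}

For instance, the links of minimizing cones of both kinds can have homological torsion of any order. The main ingredient is a correspondence between cubic forms and cones. Let $G\subset O(m)$ be a finite group with no nonzero fixed vector, and let $\cV$ be the space of $G$-invariant cubic forms on $\R^m$. For $p(\zeta)=\sum T_{ijk}\zeta_i\zeta_j\zeta_k$, with $T$ symmetric, we set
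\begin{equation}\label{e:AB}
\cA(p)=\sum T_{iab}T_{jab}T_{ice}T_{jce}\,,\qquad \cB(p)=\sum T_{iab}T_{ice}T_{jac}T_{jbe}\,,
\end{equation}
and we denote by $\cV_1$ the sphere $\{6|T|^2=1\}$ of $\cV$. A cubic is \emph{nonsingular} if its only real critical point is the origin.

\begin{deff}\label{d:critical}
Let $\beta\in\R$. A cubic $p_*\in\cV_1$ is $\beta$-critical if it is nonsingular and is a nondegenerate critical point of the restriction of $\cA+\beta\cB$ to $\cV_1$.
\end{deff}

\begin{theo}[Minimizing cones from cubic forms]\label{t:cubic}
There is an absolute constant $\beta_0>0$ with the following property. Let $p_*\in\cV_1$, let $n$ be large enough, and let
$$
Z_n=\big\{(z_1,\dots,z_n)\in(\R^m)^n\ :\ |z|=1,\ p_*(z_1)+\dots+p_*(z_n)\le0\big\}.
$$
\begin{enumerate}[(i)]
\item If $p_*$ is $\beta_0$-critical, there is a minimizing cone $b$ in $\R^{mn}$ with an isolated singularity such that $\{b=0\}\cap\de B_1$ is isotopic to $Z_n$.
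\item If $p_*$ is $1$-critical, there is a closed perimeter-minimizing cone $E\subset\R^{mn}$, with $\de E$ smooth away from the origin, such that $E\cap\de B_1$ is isotopic to $Z_n$.
\end{enumerate}
\end{theo}

{\it The known constructions of minimizing cones} in codimension one reduce the equation to one or two variables, by means of a group action or an isoparametric foliation. This is the case for the one-phase cones listed above and for the classical area-minimizing hypercones \cite{BDG,La,FK,Lw}. It is also the case for the recent non-isoparametric hypercones of Cui \cite{Cu}, whose links are spheres, and of Zhang \cite{Zh}, whose links have arbitrarily large first Betti number. These last results are the closest to Theorem \ref{t:area} that we know of.

{\it Here the dimension is the perturbation parameter}, and only a finite symmetry group is imposed. A sum of many independent copies of a harmonic polynomial is nearly isoparametric on most of the sphere, an elementary instance of the fourth moment phenomenon of Nualart and Peccati \cite{NP}. Several other ingredients have well-known precedents. Elliptic equations in high dimension degenerate to parabolic ones, as in \cite[Section 6]{Pe}; here the limit is a one-dimensional flame propagation problem of the type studied in \cite{CaVa}. We solve modulo an approximate kernel and remove the error by a balancing formula, as in gluing constructions \cite{Ka}. We pass from $L^2$ to $L^r$ by Gross's argument \cite{Gr}. Minimality follows from a curvature criterion in the spirit of Lawlor \cite{Lw}, proved with barriers as in \cite{DJ} and with subcalibrations as in \cite{DP}.

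The dimensions we obtain are very large and not explicit, and the links have much more homology than that of $K$. We do not decide whether the cones are integrable, so the question of the optimality of the logarithmic rate in \cite{ESV} is left open.

\subsection{Sketch of the proof and plan of the paper}
Let $s=n^{-1/2}\sum_jp(z_j)$, with $p$ close to $p_*$. Invariant functions on $\R^{mn}$ are functions of $s$ and of averages $M=\frac1n\sum_jq(z_j)$, which vary slowly. To leading order, the Laplacian is a diffusion in $s$ plus a transport in $M$. This is set up in Section \ref{s:prel} and Appendix \ref{a:formal}, and it yields an approximate cone whose error is smaller than any given power of $n$.

In Section \ref{s:cubic} we prove Theorem \ref{t:cubic}. The linearized operator converges to an Ornstein-Uhlenbeck operator whose kernel corresponds to the variations of $p$. Modulo this kernel we invert it in H\"older spaces, with a norm that is polynomial in $n$. The approximate cone can therefore be corrected, up to a finite-dimensional obstruction. The leading term of the obstruction is the differential of $\cA+\beta_0\cB$.

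Section \ref{s:main} is algebraic. We first find a cubic whose negative set contains a suspension of $K$ as a homotopy retract. We then couple each of its monomials weakly to many auxiliary variables. The coupling is too weak to affect the topology, but the numbers of auxiliary variables can be chosen so that the resulting cubic is $\beta$-critical.

\section{Notations and preliminary results}\label{s:prel}

\subsection{Cubic forms and Gaussian integrals}
We fix $G$ and a nonsingular $p_*\in\cV_1$. The cubic $p$ ranges in a small closed ball $\cU\subset\cV_1$ around $p_*$, consisting of nonsingular cubics. Constants $C,c>0$ depend only on $G$ and $p_*$. For matrices and tensors, $\|\cdot\|$ is the operator norm and $|\cdot|$ the Euclidean norm.

Let $\E$ be the mean for the standard Gaussian measure on $\R^m$. Let $\Pi_\ell$ be the projection on the Hermite polynomials of degree $\ell$, that is, on the kernel of $\Delta-\zeta\cdot\nabla+\ell$. For Hermite polynomials $f,g,h$, integration by parts gives
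\begin{equation}\label{e:triple}
\E[f\,\nabla g\cdot\nabla h]=\tfrac12(\deg g+\deg h-\deg f)\,\E[fgh].
\end{equation}
There is no invariant linear form, so the elements of $\cV$ are harmonic. They are thus Hermite polynomials, and $\E p^2=1$ on $\cV_1$. Let $p^\perp$ be the orthogonal complement of $p$ in $\cV$. For $r=1,2$ and $q\in p^\perp$ we set
$$
\Gamma_r=(3-r)\,\Pi_{2r}(p^2),\qquad e_r(q)=\E\big[pq\,\Pi_{2r}(p^2)\big].
$$
By \eqref{e:triple}, $|\nabla p|^2=3+\Gamma_1+\Gamma_2$. Wick's formula gives $\E(\Pi_2p^2)^2=648\cA$ and $\E(\Pi_4p^2)^2=648(\cA+2\cB)$, so that, as covectors on $\cV_1$,
\begin{equation}\label{e:er}
e_1=162\,d\cA\,,\qquad e_2=162\,d(\cA+2\cB).
\end{equation}
We combine \eqref{e:triple} with the identity
$2\nabla^2h(\nabla f,\nabla g)=\nabla f\cdot\nabla(\nabla g\cdot\nabla h)+\nabla g\cdot\nabla(\nabla f\cdot\nabla h)-\nabla h\cdot\nabla(\nabla f\cdot\nabla g)$
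to obtain, for $q\in p^\perp$,
\begin{equation}\label{e:ident}
\begin{gathered}
\E[q\,\nabla^2p(\nabla p,\nabla p)]=\E[p\,\nabla^2q(\nabla p,\nabla p)]=e_1(q)+e_2(q),\\
\E[\nabla^2q(\nabla p,\nabla\Gamma_r)]=2(3-r)e_r(q),\qquad \E[\nabla^2q(\nabla p,\zeta)]=0 .
\end{gathered}
\end{equation}

\subsection{The one-dimensional profile}
Let $\gamma=\varphi(s)\,ds$ be the standard Gaussian measure on $\R$, and let
$$
L_\ell R=3(R''-sR')+(1-\ell)R,\qquad \Psi_\ell(s)=\int_0^\infty w^{(\ell-4)/3}e^{-w^2/2-sw}\,dw\quad(\ell\ge2).
$$
Then $L_\ell\Psi_\ell=0$. A positive multiple $\Phi$ of $s\Psi_3-\Psi_3'$ solves $L_0\Phi=0$, and $\Phi'$ is a positive multiple of $\Psi_3$. So $\Phi$ is increasing and concave, $\Phi(0)>0$, and $\Phi$ has a unique zero $\xi<0$. We normalize $3\Phi'(\xi)^2=1$ and set
$$
\Psi_0=\Phi,\qquad \vartheta=\gamma\big((\xi,\infty)\big),\qquad \mathsf bR=R'(\xi)-\xi R(\xi).
$$
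A smooth function on a half-line is \emph{tempered} if each of its derivatives grows at most polynomially.

\begin{lemma}\label{l:ode}
Let $\ell\in\{0,2,3,4,\dots\}$.
\begin{enumerate}[(i)]
\item The solutions of $L_\ell R=0$ in $L^2((\xi,\infty),\gamma)$ are the multiples of $\Psi_\ell$, and $\mathsf b\Psi_\ell=0$ if and only if $\ell=3$. If $f$ is tempered on $[\xi,\infty)$, then $L_\ell R=f$ has a tempered solution.
\item $4|\xi|\varphi(\xi)>\vartheta$.
\end{enumerate}
\end{lemma}

\begin{proof}
At infinity $\Psi_\ell\sim c\,s^{(1-\ell)/3}$. By reduction of order, an independent solution grows like a power times $e^{s^2/2}$, and $-\frac13\Psi_\ell\int_1^s\Psi_\ell^{-2}\varphi^{-1}(\int_t^\infty\Psi_\ell f\,d\gamma)\,dt$ extends to a tempered solution of $L_\ell R=f$. We have $\mathsf b\Phi\ne0$, and $\mathsf b\Phi'=0$ by the equation for $\Phi$. For $\ell\ge2$, Green's formula gives
$(\ell-3)\int_\xi^\infty\Psi_\ell\Phi'\,d\gamma=-3\varphi(\xi)\Phi'(\xi)\,\mathsf b\Psi_\ell$, and the integral is positive. This proves (i).

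For (ii), we expand
$$
\frac{\Phi(s)}{\Phi'(0)}=\varkappa\Big(1-\frac{s^2}6-\frac{5s^4}{216}-\cdots\Big)+\Big(s+\frac{s^3}9+\cdots\Big),\qquad \varkappa=3\sqrt2\,\frac{\Gamma(5/6)}{\Gamma(1/3)}\in(1.7,1.9).
$$
For $j\ge1$, the ratio of the coefficients of $s^{j+2}$ and $s^j$ is $\frac{j-1/3}{(j+1)(j+2)}\in(0,\frac16)$. Hence $\Phi(-1)/\Phi'(0)\ge1.7\cdot0.8-1.2>0$ and $\Phi(-1.2)/\Phi'(0)\le1.9\cdot0.712-1.392<0$. So $1<|\xi|<1.2$, and $4|\xi|\varphi(\xi)>4.8\,\varphi(1.2)>0.93$, while $\vartheta<0.89$.
\end{proof}

\subsection{Fast and slow variables}
Let $d=mn$ and $z=(z_1,\dots,z_n)\in(\R^m)^n$. For a function $q$ on $\R^m$ we write $\av q=\frac1n\sum_jq(z_j)$. A function on $\R^d$ is \emph{invariant} if it is invariant under $G^n$ and under the permutations of the $z_j$. The invariant polynomials are generated by the $\av q$ with $q$ a $G$-invariant polynomial. We set
$$
\eps=n^{-1/4},\qquad s_q=\sqrt n\,\av q\ \ (q\in\cV),\qquad s=s_p,\qquad a=|\nabla s|^2=\av{|\nabla p|^2},\qquad\rho=\av{|\zeta|^4}^{1/4}.
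$$
Then $\rho$ is an $\eps$-Lipschitz norm, $\max_j|z_j|\le\rho/\eps$, and $c\rho^4\le a\le C\rho^4$ because $p$ is nonsingular. For a $G$-invariant form $q$ of degree $\ell$, let $M_q=\eps^{(\ell-4)_+}\av q$. From $\av{|\zeta|^\ell}\le\eps^{-(\ell-4)_+}\rho^\ell$ we get
\begin{equation}\label{e:slow}
\begin{gathered}
\|\nabla^iM_q\|\le C_q\,\eps^i\rho^{\ell-i}\quad(i\ge0),\qquad |\nabla^2M_q|\le C_q\,\eps^2\rho^{\ell-2},\qquad|\Delta M_q|\le C_q\,\rho^{\ell-2},\\
\|\nabla^is\|\le C\eps^{i-1}\rho^{3-i}\quad(i\ge1),\qquad|\nabla^2s|\le C\rho,\qquad\Delta s=0 .
\end{gathered}
\end{equation}

We now regard $s$ and the $M_q$ as independent variables, where $q$ runs over a basis of $p^\perp$, depending smoothly on $p$, and over bases of the $G$-invariant forms of degrees $2,4,5,6,\dots$. We denote the latter variables collectively by $M$. We give $s$ the weight $3$ and $M_q$ the weight $\deg q$, and write $\lambda\cdot M$ for the corresponding dilation. Note that $M_p=\eps^2s$ and $M_1=1$. Moreover,
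$$
\nabla M_q\cdot\nabla M_{q'}=\eps^{i}M_{\nabla q\cdot\nabla q'},\qquad\nabla s\cdot\nabla M_q=\eps^{j}M_{\nabla p\cdot\nabla q},\qquad\Delta M_q=\eps^{k}M_{\Delta q},
$$
with integers $i\ge2$, $j\ge1$ and $k\ge0$, where $k=0$ exactly when $\deg q\le4$. Let $D$ be the vector field with $DM_q=\frac12M_{\Delta q}$ if $\deg q\le4$, and $DM_q=0$ otherwise. For a function $U(s,M)$ of finitely many variables, the chain rule gives
\begin{equation}\label{e:chain}
\tfrac12\Delta U=\tfrac a2\,\de_s^2U+DU+\sum_{j\ge1}\eps^jA_jU,\qquad|\nabla U|^2=a\,(\de_sU)^2+\sum_{j\ge1}\eps^jA_j'(U,U).
\end{equation}
The sums are finite. The differential operators $A_j,A_j'$ have polynomial coefficients, lower the weight by $2$, and do not depend on $n$.

Let $M(t)=e^{tD}M$ be the flow of $D$. Then $a(M(t))$ is a quadratic polynomial with leading term $3t^2$. Let $\mathcal M$ be the open set of those $M$ for which it is positive on $[0,\infty)$. At a point $z\ne0$ we have $a(M(t))=\av{e^{t\Delta/2}|\nabla p|^2}\ge c(\rho^4+t^2)$. So, for any finite set of variables, $\rho^{-1}\cdot M(z)$ stays in a compact subset of $\mathcal M$ that is independent of $n$. We set $M^*=e^D0$. Thus $M_q^*=\E q$ if $\deg q\le4$, and $M^*_q=0$ otherwise.

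\begin{deff}
A function $f(x,M)$ on $[0,\infty)\times\mathcal M$ is admissible of degree $h$ if it depends on finitely many variables, is smooth in $(x,M,p)$, satisfies $f(\lambda^3x,\lambda\cdot M)=\lambda^hf(x,M)$, and each of its derivatives grows at most polynomially in $x$, locally uniformly in $(M,p)$.
\end{deff}

The next lemma solves the equations produced by \eqref{e:chain}, in the variable $x=s-\sigma(M)$. It is proved in Appendix \ref{a:formal}.

\begin{lemma}\label{l:formal}
\begin{enumerate}[(i)]
\item There are admissible functions $V_0(x,M)$ and $\sigma_0(M)$, of degrees $1$ and $3$, such that $\de_xV_0>0$ and
$$
DV_0+\tfrac a2\de_x^2V_0-(D\sigma_0)\de_xV_0=0,\qquad V_0|_{x=0}=0,\qquad\de_xV_0|_{x=0}=a^{-1/2}.
$$
Moreover $\sigma_0(M^*)=\xi$ and, for $s>\xi$,
$$
V_0(s-\sigma_0(M),M)=\Phi(s)+R_1(s)\av{\Gamma_1}+R_2(s)\av{\Gamma_2}+O(|M-M^*|^2),
$$
where $R_1=-\frac14\Phi''$ and $R_2=-\frac12\Phi''-\frac16\Phi'(\xi)\Psi_4$.
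\item Let $f(x,M)$ and $h(M)$ be admissible of degrees $-1$ and $-2$. There are $q\in p^\perp$, smooth in $p$, and admissible $V(x,M)$, $\sigma(M)$ of degrees $1$, $3$, such that
$$
DV+\tfrac a2\de_x^2V-(D\sigma_0)\de_xV-(D\sigma)\de_xV_0=f,\qquad V|_{x=0}=0,\qquad\de_xV|_{x=0}=h+a^{-5/4}M_q .
$$
\item Let $f(M)$ be admissible of degree $1$. There are $q\in p^\perp$, smooth in $p$, and an admissible $\sigma(M)$ of degree $3$, such that $D\sigma=f+a^{-1/2}M_q$.
\end{enumerate}
\end{lemma}

\section{Proof of Theorem \ref{t:cubic}}\label{s:cubic}
We first define an approximate cone and state three propositions, from which (i) follows. We then prove the propositions, and treat the area functional in the last subsection.

We work on the sphere $S=\de B_{\sqrt d}\subset\R^d$, on which $1\le\rho\le\eps\sqrt d$. Integrals over domains and hypersurfaces of $S$ are taken with respect to the Hausdorff measure divided by the volume of $S$. A $1$-homogeneous function is harmonic when its trace on $S$ is annihilated by $L=\Delta_S+\frac{d-1}d$.

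\subsection{Definition of the approximate cone and its main properties}
Given $J\in\mathbb N$, we set
$$
V=\sum_{j=0}^J\eps^jV_j,\qquad\sigma=\sum_{j=0}^J\eps^j\sigma_j,\qquad\bar q=\sum_{j=1}^J\eps^jq_j,\qquad F=s-\sigma(M),\qquad\bar u=V(F,M).
$$
Consider the errors $\Delta\bar u$ in $\{F\ge0\}$ and $|\nabla\bar u|^2-1-a^{-3/4}\av{\bar q}$ on $\{F=0\}$. By \eqref{e:chain}, they are polynomials in $\eps$ whose coefficients are admissible functions of $(F,M)$, independent of $n$. The constant terms vanish by Lemma \ref{l:formal} (i). The vanishing of the coefficients of $\eps^j$ is a problem of the form (ii) for $(V_j,\sigma_j,q_j/2)$, with data determined by the previous terms. We solve these problems for $j\le J$, and set
$$
\Omega=\{F>0\}\cap S,\qquad\Sigma=\de\Omega,\qquad\eta=F/\rho^3 .
$$

From now on $n$ is large depending on $J$. Then the terms with $j\ge1$ are absorbed in the leading ones, and the constants $C,c$ \emph{do not depend on $J$}. By \eqref{e:slow},
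\begin{equation}\label{e:F}
|\sigma|\le C\rho^3,\qquad|\nabla\sigma|\le C\eps\rho^2,\qquad\|\nabla^2F\|\le C\eps\rho,\qquad|\nabla^2F|+|\Delta F|\le C\rho .
\end{equation}
In particular $\Sigma$ is smooth, with inner normal $\nu=\nabla F/|\nabla F|$. The sets $\{s\le\theta\sigma\}\cap S$, $\theta\in[0,1]$, give an isotopy from $\{s\le0\}\cap S$ to $S\setminus\Omega$. Moreover,
\begin{equation}\label{e:layer}
\bar u\ge c\rho\eta,\qquad c\le|\nabla_S\bar u|\le C,\qquad\|\nabla_S^2\bar u\|\le C/\rho\qquad\text{on }\{0\le\eta\le1\}.
\end{equation}

We use the weight and the norms
$$
\omega=(1+e^{-A\eta})\,(1+\eta/N)^N,\qquad\|v\|_{(j)}=\sup_{z\in\Omega}\,\omega(z)^{-1}\|v\|_{C^{j,1/2}(\Omega\cap B_c(z))},
$$
and the corresponding unweighted norms on $\Sigma$. The constant $A\le C$ is chosen in \eqref{e:weight}. The exponent $N=N(J)$ is larger than the growth exponents in $x$ of the errors and of their first two derivatives. Thus
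\begin{equation}\label{e:error}
\|L\bar u\|_{(1)}+\big\||\nabla_S\bar u|^2-1-a^{-3/4}\av{\bar q}\big\|_{(1)}\le n^C\eps^J,
\end{equation}
where the second norm is taken on $\Sigma$.

\begin{prop}[Solution up to a multiplier]\label{p:solve}
If $J$ is large enough, then for all large $n$ and all $p\in\cU$ there are $q\in p^\perp$, an embedding $\Xi:\overline\Omega\to S$ and a function $u$ on the closure of $\Omega'=\Xi(\Omega)$, such that
$$
Lu=0\ \text{ in }\Omega',\qquad u=0\ \text{ and }\ |\nabla_Su|^2=1+a^{-3/4}\av q\ \text{ on }\Sigma'=\de\Omega' .
$$
They depend continuously on $p$, and $\|\Xi-\mathrm{id}\|_{C^{2,1/2}}+\|u\circ\Xi-\bar u\|_{(2)}\le n^{-10}$.
\end{prop}

We fix such a $J$, and define a continuous covector field $\cO_n$ on $\cU$ by
$$
\cO_n(p)[q']=\int_{\Omega'}\big(s_{q'}\nabla^2s-s\,\nabla^2s_{q'}\big)(\nabla_Su,\nabla_Su),\qquad q'\in p^\perp .
$$

\begin{prop}[The obstruction]\label{p:obstruction}
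For large $n$, if $\cO_n(p)=0$ then $q=0$. Moreover, uniformly on $\cU$,
$$
6n\,\cO_n\longrightarrow2|\xi|\varphi(\xi)\,e_1+\big(4|\xi|\varphi(\xi)-\vartheta\big)\,e_2 .
$$
\end{prop}

\begin{prop}[A criterion for minimality]\label{p:min}
Let $d\ge100$. Let $b\ge0$ be $1$-homogeneous and harmonic in $\{b>0\}$, with $\{b>0\}\cap\de B_1$ a smooth domain on whose boundary $|\nabla b|=1$. On the unit sphere, let $\delta$ be the distance from $\{b>0\}$. Suppose that, on the unit sphere,
\begin{enumerate}[(a)]
\item $|\nabla_{\de B_1}b|\ge1-\frac d{100}b$ on $\{0<b\le4/d\}$;
\item $\delta$ is smooth on the closure of $\{0<\delta<5/d\}$, and $|\Delta_{\de B_1}\delta|\le\frac d{100}$ there.
\end{enumerate}
Then $b$ is a minimizing cone.
\end{prop}

\subsection{The geometry of $\Sigma$}\label{ss:collar}
By \eqref{e:F}, the second fundamental form $A_\Sigma$ and the mean curvature $H_\Sigma$ satisfy $|A_\Sigma|+|H_\Sigma|\le C$. Also, for $z\in\Sigma$ we have $\|\nabla^2F\|\le C\eps|\nabla F(z)|$ in $B_1(z)$, so $\Sigma$ has tangent balls of a fixed radius on both sides. Let $\delta$ be the signed distance from $\Sigma$ in $S$. The Riccati equation $\de_\delta\Delta_S\delta=-|\nabla_S^2\delta|^2-\frac{d-2}d$ gives
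\begin{equation}\label{e:riccati}
|\Delta_S\delta-H_\Sigma|\le C|\delta|\qquad\text{on }\{|\delta|\le c\}.
\end{equation}
The same holds for any smooth hypersurface that is $n^{-10}$-close to $\Sigma$ in $C^2$. It follows that the normal exponential map of $\Sigma\times[-c,c]$ has bi-Lipschitz constant at most $C$ and Jacobian between $c$ and $C$. In particular we have the trace inequality
\begin{equation}\label{e:trace}
\int_\Sigma w^2\le C\int_\Omega\big(w^2+|w||\nabla_Sw|\big).
\end{equation}

Let $X$ be either $\Omega$ or $\Sigma$. We extend functions on $\Omega$ by reflection in $\delta$, and functions on $\Sigma$ constantly in $\delta$, and then cut off in $\delta$. This gives extension operators from $X$ to $S$ which preserve invariance and have norm at most $C$ in $L^2$ and in $H^1$. Since $\mathrm{Ric}_S\ge\frac12$, we have $\int_Sw^2\log w^2\le4\int_S|\nabla_Sw|^2$ whenever $\int_Sw^2=1$ \cite{BE}. Applying this to the extension, and using $t\log t\ge-1$, we get
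\begin{equation}\label{e:lsi}
\int_Xw^2\log w^2\le C+C\int_X|\nabla w|^2\qquad\text{whenever }\int_Xw^2=1 .
\end{equation}

\subsection{Proof of Theorem \ref{t:cubic} (i)}
Set
$$
\beta_0=\frac{2\,(4|\xi|\varphi(\xi)-\vartheta)}{6|\xi|\varphi(\xi)-\vartheta},
$$
which is positive by Lemma \ref{l:ode} (ii). By \eqref{e:er} and Proposition \ref{p:obstruction}, $n\cO_n$ converges uniformly to a positive multiple of $d(\cA+\beta_0\cB)$, which has a nondegenerate zero at $p_*$. By degree theory, for large $n$ there is $p\in\cU$ with $\cO_n(p)=0$, and hence $q=0$. So $|\nabla_Su|=1$ on $\Sigma'$, and $\Sigma'$ is smooth by \cite{KN}.

Each nodal domain of $u$ has the same first Dirichlet eigenvalue as a hemisphere. By the Faber-Krahn inequality on the sphere \cite{Sp}, it has at least half of the volume of $S$. Thus there is only one nodal domain, and $u>0$ in $\Omega'$. Let $b$ be the $1$-homogeneous extension of $u$, extended by zero. The link of $\{b=0\}$ is isotopic to that of $\{s\le0\}$, and hence to $Z_n$, since the cubics in $\cU$ are nonsingular.

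It remains to check the hypotheses of Proposition \ref{p:min}. As $u$ is superharmonic on $\Omega'$, \eqref{e:layer} gives $u\ge c$ on $\Xi(\{\eta\ge1\})$. Starting from a point with $u<c$, the gradient line of $-u$ therefore stays in $\Xi(\{\eta\le1\})$, and by \eqref{e:layer} it reaches $\Sigma'$ within length $Cu$. Hence $|\nabla_Su|\ge1-Cu$ on $\{0<u<c\}$. After rescaling to the unit sphere, this and \eqref{e:riccati} become
$$
|\nabla_{\de B_1}b|\ge1-C\sqrt d\,b\ \text{ on }\{0<b<c/\sqrt d\},\qquad|\Delta_{\de B_1}\delta|\le C\sqrt d\ \text{ on }\{0<\delta<c/\sqrt d\}.
$$
These imply (a) and (b) for large $n$.\qed

\subsection{The Gaussian limit}
Let $h_0=p,h_1,h_2,\dots$ be an orthonormal basis of the $G$-invariant Hermite polynomials orthogonal to $1$ and $|\zeta|^2$. Let $\ell_\alpha\ge2$ be the degree of $h_\alpha$, and $X_\alpha=\sqrt n\av{h_\alpha}$, so that $X_0=s$. On $S$, an invariant polynomial of degree at most $k$ is a polynomial in the $X_\alpha$ of weighted degree at most $k$.

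A \emph{Hermite monomial} is a finite product $\mathcal H=\prod_{\alpha\ge1}\mathrm{He}_{k_\alpha}(X_\alpha)$ of one-variable Hermite polynomials. Its weight is $\ell=\sum k_\alpha\ell_\alpha$. The weight is never $1$, and it is $3$ only if $\mathcal H=s_q$ for some $q\in p^\perp$. We write $o(1)$ for a function which tends to zero in $L^r(S)$ and $L^r(\Sigma)$, where it is defined, for all $r<\infty$ and uniformly in $p$.

\begin{lemma}\label{l:clt}
On $S$, the $X_\alpha$ converge in law, with all their moments, to independent standard Gaussians. They are bounded in every $L^r(\Sigma)$, and $\av q=\E q+o(1)$ for every $G$-invariant polynomial $q$. Moreover,
$$
\Delta_SX_\alpha=-\ell_\alpha X_\alpha+o(1),\qquad\nabla_SX_\alpha\cdot\nabla_SX_\beta=\ell_\alpha\delta_{\alpha\beta}+o(1),\qquad\|\nabla_S^2X_\alpha\|=o(1).
$$
Finally $\sigma=\xi+o(1)$, $\de_\nu X_\alpha=\sqrt3\,\delta_{\alpha0}+o(1)$, and for every polynomial $Q$ in $X_1,X_2,\dots$ the integral $\int_\Sigma Q$ tends to $\sqrt3\,\varphi(\xi)$ times the Gaussian mean of $Q$.
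\end{lemma}

\begin{proof}
A uniform point of $S$ is $z=g/R$, where $g$ is a standard Gaussian vector and $R=|g|/\sqrt d$. The central limit theorem applies to the $X_\alpha(g)$. The variable $\sqrt n(R-1)$ is bounded in every $L^r$, and $\E[\zeta\cdot\nabla h_\alpha]=\E[(|\zeta|^2-m)h_\alpha]=0$. So Taylor's formula gives $X_\alpha(z)-X_\alpha(g)\to0$ in every $L^r$. The bounds on $\Sigma$ follow from \eqref{e:trace}. On $S$, the function $\sqrt n(\av q-\E q)$ is a fixed linear combination of the $X_\alpha$, so $\av q=\E q+o(1)$. With $\mathsf E=z\cdot\nabla$, we have
$$
\Delta_S=\Delta-\mathsf E-\tfrac1d(\mathsf E^2-2\mathsf E),\qquad\nabla_SX_\alpha\cdot\nabla_SX_\beta=\av{\nabla h_\alpha\cdot\nabla h_\beta}-\tfrac1m\av{\zeta\cdot\nabla h_\alpha}\av{\zeta\cdot\nabla h_\beta},
$$
and $\|\nabla^2_SX_\alpha\|\le\eps\av{|\nabla^2h_\alpha|^4}^{1/4}+\frac1d|\mathsf EX_\alpha|$. This gives the three displayed formulas. Next, $M=M^*+o(1)$, so $\sigma=\xi+o(1)$, and \eqref{e:F} gives the formula for $\de_\nu X_\alpha$. The last claim follows from $\int_\Sigma Q\,\de_\nu s=-\int_\Omega(Q\Delta_Ss+\nabla_SQ\cdot\nabla_Ss)$ and $\int_\xi^\infty s\,d\gamma=\varphi(\xi)$.
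\end{proof}

\subsection{The linearized problem and the proof of Proposition \ref{p:solve}}
On $\Sigma$ we set
$$
H=\frac{\de_\nu\big(|\nabla_S\bar u|^2-a^{-3/4}\av{\bar q}\big)}{2|\nabla_S\bar u|^2},\qquad\kappa=\frac{a^{-3/4}}{2|\nabla_S\bar u|}.
$$
By \eqref{e:layer}, $|H|\le C/\rho$. By Lemma \ref{l:clt}, $H=3\Phi''(\xi)+o(1)=\sqrt3\,\xi+o(1)$, and $\kappa$ is a positive constant up to $o(1)$.

\begin{lemma}\label{l:linear}
For invariant $f\in C^{0,1/2}(\overline\Omega)$ and $h\in C^{1,1/2}(\Sigma)$ there is a unique pair $(v,q)$, with $v$ invariant and $q\in p^\perp$, such that
$$
Lv=f\ \text{ in }\Omega,\qquad\de_\nu v-Hv=h+\kappa s_q\ \text{ on }\Sigma,\qquad\int_\Omega v\,s_{q'}=0\ \text{ for all }q'\in p^\perp .
$$
It satisfies $\|v\|_{(2)}+|q|\le n^C\big(\|f\|_{(0)}+\|h\|_{(1)}\big)$.
\end{lemma}

\begin{proof}
The problem has Fredholm index zero, so it suffices to prove the estimate.

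\noindent{\bf Step 1. The $L^2$ estimate.} We claim that $\|v\|_{L^2}+|q|\le C_J(\|f\|_{L^2}+\|h\|_{L^2})$ for large $n$. Otherwise, along a sequence $n\to\infty$, there are solutions with $\|v\|_{L^2}+|q|=1$ and $f,h\to0$ in $L^2$. By \eqref{e:trace}, $v$ is bounded in $H^1(\Omega)$ and in $L^2(\Sigma)$. We pass to a subsequence along which $p$ and $q$ converge. We may also assume that for each Hermite monomial $\mathcal H$ there is $R\in L^2((\xi,\infty),\gamma)$ with
$$
\int_\Omega v\,\psi(s)\,\mathcal H\longrightarrow\int_\xi^\infty R\psi\,d\gamma
$$
for all continuous $\psi$ of polynomial growth.

Let $\ell$ be the weight of $\mathcal H$, and take $\psi\in C_c^\infty(\R)$ with $\mathsf b\psi=0$. By Lemma \ref{l:clt}, $L(\psi\mathcal H)=(L_\ell\psi)\mathcal H+o(1)$, and $(\de_\nu-H)(\psi\mathcal H)=o(1)$ on $\Sigma$. Green's formula then gives
$$
\int_\xi^\infty R\,L_\ell\psi\,d\gamma=c\,\psi(\xi)\,q_{\mathcal H},
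$$
where $c>0$, and $q_{\mathcal H}$ is the limit of $\E[qh_\alpha]$ if $\mathcal H=X_\alpha$ has weight $3$, and is zero otherwise. So $L_\ell R=0$, and $\mathsf bR$ is a nonzero multiple of $q_{\mathcal H}$. We apply Lemma \ref{l:ode} (i). If $\ell\ne3$, then $R=0$. If $\ell=3$, then $R$ is a multiple of $\Phi'$, so $\mathsf bR=0$ and $q_{\mathcal H}=0$. The orthogonality condition gives $\int R\,d\gamma=0$, so again $R=0$.

Thus $q\to0$, and $\int_\Omega vQ\to0$ for every fixed polynomial $Q$ in the $X_\alpha$. Let $Q_k$ be the projection of the extension of $v$ on the spherical harmonics of degree at most $k$. The remaining eigenvalues of $-\Delta_S$ are larger than $k$, so $\|v-Q_k\|_{L^2(\Omega)}\le Ck^{-1/2}$. Being invariant, $Q_k$ is a polynomial of weighted degree at most $k$ in the $X_\alpha$. Its coefficients are bounded as $n\to\infty$, because the Gram matrix of the monomials has an invertible limit. Hence $\limsup\int_\Omega v^2\le Ck^{-1/2}$ for every $k$, a contradiction.

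\noindent{\bf Step 2. The weight.} Since $\rho$ is convex and $\eps$-Lipschitz, \eqref{e:F} gives $|\nabla\eta|\le C(1+\eps\eta)$ and $\Delta\eta\le C(1+\eps\eta)$ in $\Omega$. By \eqref{e:slow}, also $|\Delta\eta|\le C(1+\eta)$. These bounds hold for $\nabla_S$ and $\Delta_S$ too, as $\eta$ is $0$-homogeneous. On $\Sigma$ we have $\de_\nu\eta\ge c/\rho$. Thus, for a large constant $A$ and for $\eps N\le1$,
\begin{equation}\label{e:weight}
|\nabla_S\omega|\le C\omega\ \text{ and }\ \Delta_S\omega\le C\omega\ \text{ in }\Omega,\qquad H-\de_\nu\log\omega\ge1/\rho\ge1/n\ \text{ on }\Sigma,
\end{equation}
with $C$ independent of $N$. In Appendix \ref{a:schauder} we prove that
\begin{equation}\label{e:schauder}
\|v\|_{(2)}\le n^C\big(\|Lv\|_{(0)}+\|\de_\nu v-Hv\|_{(1)}+\sup|v/\omega|\big).
\end{equation}

\noindent{\bf Step 3. The $L^\infty$ estimate.} Since $\eta\le C(1+|s|)$, the weight $\omega$ is bounded in every $L^r$, by a constant depending on $J$ and $r$. We normalize $\|f\|_{(0)}+\|h\|_{(1)}=n^{-C}$, with $C$ so large that, by Step 1,
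$$
\|v\|_{L^2}\le1,\qquad\|f\|_{(0)}\le1,\qquad\|h+\kappa s_q\|_{(1)}\le1/n .
$$
Let $\tilde v=v/\omega$ and $w=\max\{|\tilde v|,1\}$. By \eqref{e:weight}, on the set $\{w>1\}$ we have $-\Delta_Sw\le C(|\nabla_Sw|+w)$ in $\Omega$ and $\de_\nu w\ge0$ on $\Sigma$. Testing with $w^{r-1}-1$ gives $\int|\nabla_Sw^{r/2}|^2\le Cr\int w^r$ for $r\ge2$. With $g=w^{r/2}/\|w^{r/2}\|_{L^2}$, inequality \eqref{e:lsi} yields
$$
\frac d{dr}\log\|w\|_{L^r}=\frac1{r^2}\int_\Omega g^2\log g^2\le\frac Cr .
$$
So $\|w\|_{L^r}\le2r^C$. By \eqref{e:schauder}, $|\nabla_Sw|\le n^C\sup w$. Hence $w\ge\frac12\sup w$ on a ball of radius $n^{-C}$ contained in $\Omega$, whose normalized measure is at least $n^{-Cn}$. Therefore $\sup w\le4n^{Cn/r}r^C$. Taking $r=n^2$ we get $\sup w\le n^C$, and \eqref{e:schauder} concludes the proof.
\end{proof}

\noindent{\bf Proof of Proposition \ref{p:solve}.} Let $\chi=\chi(\eta)$ be a cut-off function equal to $1$ near $\eta=0$ and supported in $\{\eta<1\}$. Let $Z=\chi\nabla_S\bar u/|\nabla_S\bar u|^2$. For an invariant function $v$ and $\dot q\in p^\perp$, we define
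$$
\Xi(z)=\sqrt d\,\frac{z-vZ}{|z-vZ|},\qquad u\circ\Xi=\bar u+(1-\chi)v,\qquad q=\bar q+\sqrt n\,\dot q .
$$
If $\|v\|_{(2)}\le n^{-C}$, then $\Xi$ is an embedding and $u=0$ on $\Sigma'$. At a fixed point of $S$, the first variation of $u$ is $v$. Pulled back by $\Xi$, the two equations become
\begin{gather*}
L\bar u+Lv-v\,Z\cdot\nabla_SL\bar u+\mathcal N_1(v)=0,\\
\big(|\nabla_S\bar u|^2-1-a^{-3/4}\av{\bar q}\big)+2|\nabla_S\bar u|\,(\de_\nu v-Hv-\kappa s_{\dot q})+\mathcal N_2(v,\dot q)=0 .
\end{gather*}
The remainders $\mathcal N_1$ and $\mathcal N_2$ vanish to second order and are supported in $\{\eta\le1\}$. They are smooth functions of $z$, of $\dot q$, and of the $2$-jet, respectively the $1$-jet, of $v$. They are formed from functions with derivatives bounded by $n^C$, by a fixed number of compositions, contractions and inversions of matrices close to the identity. So, on a ball of radius $\lambda\le n^{-C}$ for the norm $\|v\|_{(2)}+|\dot q|$, they are $n^C\lambda$-Lipschitz for the norms $\|\cdot\|_{(0)}$ and $\|\cdot\|_{(1)}$, respectively.

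None of these exponents depends on $J$. By \eqref{e:error} and Lemma \ref{l:linear}, for $J$ large the contraction principle gives a solution with $\|v\|_{(2)}+|\dot q|\le n^C\eps^J$. It depends continuously on $p$, and it satisfies the required bound if $J$ is large enough.\qed

\subsection{The balancing formula: proof of Proposition \ref{p:obstruction}}\label{ss:obs}
Let $q'\in p^\perp$ and $Y=s_{q'}\nabla_Ss-s\nabla_Ss_{q'}$. Since $s$ and $s_{q'}$ are spherical harmonics of the same degree, $\dv_SY=0$, and $\nabla_eY\cdot e=(s_{q'}\nabla^2s-s\nabla^2s_{q'})(e,e)$ for every tangent vector $e$. We integrate the divergence of
$2(Y\cdot\nabla_Su)\nabla_Su-(|\nabla_Su|^2-\tfrac{d-1}du^2+1)Y$
over $\Omega'$, and find
$$
2\,\cO_n(p)[q']=-\int_{\Sigma'}\big(|\nabla_Su|^2-1\big)\,Y\cdot\nu=-n^{-1/2}\int_{\Sigma'}a^{-3/4}s_q\,Y\cdot\nu .
$$
By Lemma \ref{l:clt}, the last integral converges, as a bilinear form in $(q,q')$, to a positive multiple of $\E[qq']$. This proves the first claim.

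To compute the limit of $n\cO_n$ we may replace $(u,\Omega')$ by $(\bar u,\Omega)$, thanks to the bound in Proposition \ref{p:solve}. By the chain rule, the $j$-th block of $\nabla_S\bar u=\nabla\bar u-\bar uz/d$ is
$$
n^{-1/2}\alpha\,\nabla p(z_j)+n^{-1}\nabla\psi(z_j).
$$
Here $\psi$ is a $G$-invariant polynomial of bounded degree, and $\alpha$ and the coefficients of $\psi$ are functions of $(s,M)$. By Lemma \ref{l:formal} (i), up to an additive constant in $\psi$ and errors that tend to zero in every $L^r(\Omega)$,
$$
\alpha=\Phi'(s),\qquad\psi=R_1(s)\Gamma_1+R_2(s)\Gamma_2-\tfrac1{2m}\Phi(s)|\zeta|^2 .
$$
Up to errors of the same kind, for every $f\in\cV$ we have
\begin{equation}\label{e:hess}
n\,\nabla^2s_f(\nabla_S\bar u,\nabla_S\bar u)=\alpha^2\sqrt n\,\av{\nabla^2f(\nabla p,\nabla p)}+2\alpha\,\E[\nabla^2f(\nabla p,\nabla\psi)].
\end{equation}
The polynomial $\nabla^2f(\nabla p,\nabla p)$ is odd, hence a linear combination of the $h_\alpha$. So Lemma \ref{l:clt} and \eqref{e:ident} give, with integrals over $(\xi,\infty)$,
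\begin{align*}
\lim n\,\cO_n&=(e_1+e_2)\int(1-s^2)\Phi'^2\,d\gamma-\sum_{r=1}^24(3-r)\,e_r\int s\Phi'R_r\,d\gamma\\
&=(e_1+e_2)\int\big((1-s^2)\Phi'^2+2s\Phi'\Phi''\big)\,d\gamma+\tfrac23\Phi'(\xi)\,e_2\int s\Phi'\Psi_4\,d\gamma .
\end{align*}
The first integral in the last line is $\int(s\Phi'^2\varphi)'\,ds=\frac13|\xi|\varphi(\xi)$. For the second we use $s\Phi'=\Phi''+\frac13\Phi$ and $\Psi_4(s)\varphi(s)=\gamma((s,\infty))$. Integration by parts and Green's formula give
$$
\int\Phi''\Psi_4\,d\gamma=-\vartheta\Phi'(\xi)+\int\Phi'\,d\gamma,\qquad\int\Phi'\,d\gamma=\tfrac32|\xi|\varphi(\xi)\Phi'(\xi),\qquad\int\Phi\Psi_4\,d\gamma=\tfrac34\vartheta\Phi'(\xi).
$$
So the last term equals $(\frac13|\xi|\varphi(\xi)-\frac16\vartheta)\,e_2$, as required.\qed

\subsection{Minimality: proof of Proposition \ref{p:min}}
We define a $C^{1,1}$ function $t$ on the unit sphere by
$$
t=b\ \text{ on }\{b>0\},\qquad t=-\tfrac3d\sin\theta\ \text{ on }\{b=0\},\qquad\text{where }\ \theta=\min\Big\{\tfrac d3\big(\delta+\tfrac d{100}\delta^2\big),\tfrac\pi2\Big\}.
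$$
Derivatives of $t$ are taken on the sphere. Let $r=|z|$, $k=d/25$, $w=rt$ and $\phi=r^{1-d/4}e^{-kt}$. The graphs of the functions $w+\lambda\phi$, $\lambda\in\R$, foliate $(\R^d\setminus\{0\})\times\R$. For $\tau\ge0$ we set
$$
\lambda=\frac{\tau-w}\phi,\qquad P(z,\tau)=\nabla w+\lambda\nabla\phi,\qquad\Lambda(z,\tau)=\Delta w+\lambda\Delta\phi=\dv_zP+P\cdot\de_\tau P .
$$
We claim that
\begin{equation}\label{e:signs}
(\tau-b)\Lambda\le0,\qquad|P(z,0)|\ge1\ \text{ on }\{t>0\},\qquad|P(z,0)|\le1\ \text{ on }\{t<0\}.
\end{equation}
A direct computation gives
$$
|P(z,0)|^2=(1+kt)^2|\nabla t|^2+\tfrac{d^2}{16}t^2,\qquad r^2\frac{\Delta\phi}\phi=k^2|\nabla t|^2-k\Delta t-\big(\tfrac d4-1\big)\big(\tfrac{3d}4-1\big),
$$
and the last product is at least $0.177d^2$.

In $\{t>0\}$ we have $t^2+|\nabla t|^2\le1$, because $|\nabla b|^2$ is $0$-homogeneous and subharmonic. Also $\Delta t=-(d-1)t$. So $\Delta\phi<0$ and $\Delta w=0$, which gives the first inequality there. The second is clear if $t\ge4/d$, and follows from (a) otherwise.

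In $\{t<0\}$, by (b), the Laplacian of $\delta+\frac d{100}\delta^2$ lies in $[0,k]$ wherever $\theta<\frac\pi2$. Hence $-k\le\Delta t\le0.135\,d^2|t|$ and $|\nabla t|\le1.1$. It follows that $r\Delta w\le0.135\,d^2|t|$ and $r^2\Delta\phi\le-0.17\,d^2\phi$. As $\lambda\phi\ge r|t|$, we get $\Lambda\le0$. Where $\theta<\frac\pi2$ we have $|\nabla t|=(1+\frac d{50}\delta)\cos\theta$ and $\frac d{50}\delta\le k|t|\le1$. So $|P(z,0)|^2\le\cos^2\theta+\frac9{16}\sin^2\theta\le1$, and \eqref{e:signs} is proved.

Let $v\ge0$ be a competitor in a ball. Since $d\ge3$, by truncation and cut-off we may assume that $v$ is bounded and equal to $b$ near the origin. Set $I(v)=2P(z,v)\cdot\nabla v-|P(z,v)|^2+1$. Then
$$
\dv\int_{b(z)}^{v(z)}2P(z,\tau)\,d\tau=I(v)-I(b)+2\int_b^v\Lambda\,d\tau\le I(v)-I(b),
$$
so $\int I(v)\ge\int I(b)$. With $e=1-|P(z,0)|^2$ we have $I(v)\le|\nabla v|^2+1_{\{v>0\}}+e1_{\{v=0\}}$ almost everywhere, with equality for $v=b$. By \eqref{e:signs}, $e1_{\{v=0\}}\le e1_{\{b=0\}}$. Hence $\mathcal E(v)\ge\mathcal E(b)$.\qed

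\subsection{The area functional: proof of Theorem \ref{t:cubic} (ii)}
We take $F=s-\sigma(M)$, with $\sigma=\sum_{j=1}^J\eps^j\sigma_j$ and $\bar q=\sum_{j=1}^J\eps^jq_j$. Using \eqref{e:chain}, we expand $\dv(\nabla F/|\nabla F|)-a^{-1}\av{\bar q}$ on $\{F=0\}$ in powers of $\eps$. The constant term vanishes. The coefficient of $\eps^j$ is $-2a^{-1/2}D\sigma_j-a^{-1}M_{q_j}$, plus an admissible function of degree $-1$ determined by the previous terms. By Lemma \ref{l:formal} (iii) we can thus achieve
$\|H_\Sigma-a^{-1}\av{\bar q}\|_{(0)}\le n^C\eps^J$.
The estimates \eqref{e:F}, Subsection \ref{ss:collar} and Lemma \ref{l:clt} hold as before, with $\xi$ replaced by $0$.

We look for a normal graph $\Sigma'$ over $\Sigma$ with $H_{\Sigma'}=a^{-1}\av q$, where $q=\bar q-\sqrt n\,\dot q$. The linearized problem is
$$
(\Delta_\Sigma+W)v=f+a^{-1}s_{\dot q},\qquad\int_\Sigma v\,s_{q'}=0\ \text{ for all }q'\in p^\perp,
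$$
where $W=|A_\Sigma|^2+\frac{d-2}d+\de_\nu(a^{-1}\av{\bar q})$. Here $|W|\le C$, and $W=3+o(1)$ because $\E|\nabla^2p|^2=2\,\E|\nabla p|^2$.

The estimate of Lemma \ref{l:linear} holds for this problem, with $\omega=1$. Indeed, by Lemma \ref{l:clt}, $(\Delta_\Sigma+W)\mathcal H=(3-\ell)\mathcal H+o(1)$ for a Hermite monomial of weight $\ell$. In Step 1, the monomials of weight $3$ then give $\dot q\to0$. The other monomials and the orthogonality condition give $\int_\Sigma v\mathcal H\to0$ for all $\mathcal H$. As $s=o(1)$ on $\Sigma$, we have $\int_\Sigma vQ\to0$ for every polynomial $Q$ in the $X_\alpha$. By \eqref{e:trace}, $\|v-Q_k\|_{L^2(\Sigma)}\le Ck^{-1/4}$, and Step 1 follows. Step 3 is unchanged, with $X=\Sigma$ in \eqref{e:lsi} and no boundary term. The contraction principle then gives $\Sigma'$, which is $n^{-10}$-close to $\Sigma$ in $C^{2,1/2}$ and depends continuously on $p$.

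With $Y$ as in Subsection \ref{ss:obs}, the first variation formula reads
$$
\int_{\Sigma'}\big(s_{q'}\nabla^2s-s\nabla^2s_{q'}\big)(\nu,\nu)=-\int_{\Sigma'}\dv_{\Sigma'}Y=-n^{-1/2}\int_{\Sigma'}a^{-1}s_q\,Y\cdot\nu .
$$
So $q=0$ if the left-hand side vanishes for all $q'$. Formula \eqref{e:hess} holds on $\Sigma$ for $\nu$ in place of $\nabla_S\bar u$, with $\alpha=3^{-1/2}$ and $\psi=0$. Therefore $n$ times the left-hand side converges to $3^{-1/2}\varphi(0)(e_1+e_2)(q')$. By \eqref{e:er}, $e_1+e_2=324\,d(\cA+\cB)$. By degree theory, $\Sigma'$ is minimal, and hence smooth, for some $p\in\cU$.

Finally, we rescale $\Sigma'$ to the unit sphere, and let $\delta$ be the signed distance from it. By \eqref{e:riccati}, $|\Delta\delta|\le Cd|\delta|$ on $\{|\delta|\le\pi/d\}$. Let $\theta$ be the truncation of $\frac d2\delta$ to $[-\frac\pi2,\frac\pi2]$, and let $X=\sin\theta\,\de_r+\cos\theta\,\nabla_{\de B_1}\delta$. This is a unit vector field, normal to the cone over $\Sigma'$. Where $|\theta|<\frac\pi2$,
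$$
r\dv X=\big(\tfrac d2-1\big)\sin\theta+\cos\theta\,\Delta\delta,
$$
and elsewhere $X=\pm\de_r$. So, for large $n$, $\dv X$ has the sign of $\delta$. Let $E$ be the cone over $\{\delta\le0\}$. For every set $E'$ with $E\triangle E'\Subset B_R$, the divergence theorem gives $\mathrm{Per}(E',B_R)\ge\mathrm{Per}(E,B_R)+\int_{E\triangle E'}|\dv X|$.\qed

\section{Proof of Theorems \ref{t:main} and \ref{t:area}}\label{s:main}
For a cubic form $f$ we denote by $Z(f)$ the link of $\{f<0\}$. In this section $z=(z_i)_{i\in I}$ are complex coordinates, and $\C^I$ is regarded as a real Euclidean space. A \emph{monomial} is a product of coordinates and of their conjugates.

\begin{deff}
A sparse system on $\C^I$ is a set $\mathcal S$ of cubic monomials, no two of them conjugate, which consists of all the cubes $z_i^3$ and of some monomials in three different coordinates, and has the following properties.
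\begin{enumerate}
\item[(S1)] The only monomials of degree $1$, $2$ or $3$ that are invariant under all diagonal unitary maps fixing every $\mu\in\mathcal S$ are the $|z_i|^2$, the elements of $\mathcal S$ and their conjugates.
\item[(S2)] $\cB$ vanishes on the real span $\mathcal W$ of $\{\re\mu:\mu\in\mathcal S\}$.
\end{enumerate}
\end{deff}

The contraction $\cB$ in \eqref{e:AB} has the pattern of a tetrahedron. A term of $\cB(f)$ arises by placing a monomial of $f$ at each vertex, with one factor on each adjacent edge, so that the two factors on every edge are conjugate. We call this a \emph{labelling}. In a labelling the four vertices cannot all carry $\mu$ or $\bar\mu$, where $\mu$ is a cube or involves three different coordinates, since any two of them would have to be conjugate.

\subsection{A cubic with prescribed topology}

\begin{prop}\label{p:top}
For every nonempty finite simplicial complex $K$ there are a sparse system, an integer $r\ge1$ and a nonempty open set of cubics $f\in\mathcal W$ for which $\mathrm S^rK$ is a homotopy retract of $Z(f)$.
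\end{prop}

\begin{proof}
{\bf Step 1. The system.} Embed $K$ as a polyhedron in the interior of a closed ball $B\subset(0,1)^k$, $k\ge1$. Let $U\Subset\operatorname{int}B$ be an open neighborhood of $K$ with a retraction $\pi:U\to K$. Consider the linear forms $\lambda=\sum_{i=0}^k\lambda^ix_i$ with $\lambda^0=1$ and $\sum_{i\ge1}|\lambda^i|<1$. The functions $\lambda(1,\cdot)^{2/3}$ span a dense subspace of $C(B)$, because their derivatives in the $\lambda^i$ give all monomials. So there are finitely many such forms $\lambda_\tau$, and real numbers $c_\tau$, such that
$$
g=\sum_\tau c_\tau\lambda_\tau(1,\cdot)^{2/3}\quad\text{is negative on $K$ and positive on $B\setminus U$.}
$$
By adding forms with $c_\tau=0$, we may assume that the list is invariant under the changes of sign of $x_1,\dots,x_k$. Then $\sum_\tau\lambda_\tau^2$ is a diagonal quadratic form. By adding many copies of the forms $x_0+\frac1{2k}\sum_{i\ge1}\pm x_i$, we may also assume that the off-diagonal part $\mathsf O$ of the matrix $(\sum_\tau|\lambda_\tau^i\lambda_\tau^j|)_{0\le i,j\le k}$ is invertible.

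We introduce further variables $x',x'',x_\tau,x'_\tau,x''_\tau$ and the quadratic form
$$
\mathsf q=(x'-x_0)^2+(x''-x_0)^2+\sum_\tau\Big[(x_\tau-\lambda_\tau)^2+(x'_\tau-x')^2+(x''_\tau-x'')^2\Big].
$$
Write $\mathsf q=\sum_i\mathsf q_ix_i^2+\sum_{e=ij}\mathsf q_ex_ix_j$, where $i$ runs over all the variables and $\mathsf q_e\ne0$. The pairs $e$ are the edges of a bipartite graph. We call $\{x_\tau,x_\tau',x_\tau''\}$ a \emph{triple}. The vertices of one triple are at mutual distance at least $3$, and no edge has both endpoints in triples.

We take a complex coordinate $z_i$ for each vertex and a complex coordinate $z_e$ for each edge. For $e=ij$, let $Q_e=z_iz_j$ if $\mathsf q_e<0$, and $Q_e=z_i\bar z_j$ if $\mathsf q_e>0$. The system $\mathcal S$ consists of all the cubes, the monomials $z_eQ_e$, and the monomials $z_\tau z_\tau'z_\tau''$.

\noindent{\bf Step 2. The system is sparse.} Assign to a monomial its vector of exponents modulo $3$, where a conjugate counts as $-1$. A monomial is invariant exactly when this vector lies in the span of the vectors of the edges and of the triples. We must show that a nonzero vector in this span with at most three nonzero entries is, up to sign, one of the generators.

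If the vector uses $j$ edges, it has $j$ nonzero entries at the coordinates $z_e$, so $j\le3$. The case $j=0$ is clear, since the triples are disjoint. Partition the vertices into triples and singletons. If $j=1$, the two endpoints lie in different classes, and adding a triple increases the number of nonzero entries. If $j=2$, the two edges give one or two nonzero entries in each of at least two classes. Adding triples cannot clear such a class, so there are at least four nonzero entries in all. If $j=3$, the vertex part of the combination of edges is nonzero, as the graph has no triangles, and it must be a combination of triples. So the edges cover a triple, and are therefore disjoint. But then their other endpoints carry nonzero entries and lie in no triple, a contradiction. This proves (S1).

For (S2), note that two different elements of $\mathcal S$ share at most one coordinate. Suppose that a labelling has a cube in the coordinate $i$ at one vertex, and a monomial in three coordinates $i,j,l$ at another. Then the remaining two vertices also carry the coordinates $i,j,l$, and their common edge would be labelled by both $j$ and $l$. So either all four monomials are cubes, or none is. If they are all cubes, or if two of them agree up to conjugation, then all four agree, which is impossible. We are left with four different monomials, none a cube, each of whose coordinates appears in another one. This excludes the $z_eQ_e$, and the triples are disjoint. So there is no labelling.

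\noindent{\bf Step 3. The cubic.} Let
$$
f_0=\sum_i\mathsf q_i\re z_i^3+\sum_e\mathsf q_e\re\big(\tfrac32z_eQ_e-\tfrac12z_e^3\big),\qquad f_1=\sum_\tau c_\tau\re(z_\tau z_\tau'z_\tau'').
$$
We work near the points with positive real coordinates, and use $z_i^{3/2}=x_i+\sqrt{-1}\,y_i$ as coordinates at the vertices. In each variable $z_e$, the function $f_0$ has a nondegenerate saddle at $z_e=Q_e^{1/2}$. The resulting critical value is $\mathsf q(x)-\tilde{\mathsf q}(y)$, where $\tilde{\mathsf q}$ is obtained from $\mathsf q$ by replacing each $\mathsf q_e$ with $-|\mathsf q_e|$. Completing the squares in all the variables other than $y_0,\dots,y_k$ leaves the form with matrix $-\mathsf O$. So $\tilde{\mathsf q}$ is nondegenerate.

The hypersurface $\{x_0=1\}$ is a chart of the sphere. In it, $f_0$ has a nondegenerate critical manifold at level zero, parametrized by $(x_1,\dots,x_k)$, on which $f_1=g$. By the Morse lemma with parameters, there are coordinates $(x,v_+,v_-)\in B\times D^+\times D^-$, with $D^\pm$ small closed discs, in which $f_0=|v_+|^2-|v_-|^2$. Let $r=\dim D^-\ge1$. If the discs are small, and then $\theta>0$ is small, the cubic $f=f_0+\theta f_1$ satisfies
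\begin{align*}
f&<0\quad\text{on }\ A=(K\times\{0\}\times D^-)\cup(B\times\{0\}\times\de D^-),\\
f&>0\quad\text{on }\ \big[((B\setminus U)\times D^+)\cup(B\times\de D^+)\big]\times D,
\end{align*}
for some smaller concentric disc $D\subset D^-$. These are open conditions on $f$.

We map $Z(f)$ to $\mathrm S^rK=K\wedge(D/\de D)$ as follows. A point of $B\times D^+\times D$ goes to the class of $(\pi(x),v_-)$, and every other point goes to the base point. This map is well defined and continuous by the second condition. On $A\subset Z(f)$ it is homotopic to the map that collapses the contractible subcomplex $(\{*\}\times D^-)\cup(B\times\de D^-)$. So its restriction to $A$ is a homotopy equivalence.
\end{proof}

\subsection{Making the cubic critical}

\begin{prop}\label{p:critical}
Let $\beta\ne0$, let $\mathcal S$ be a sparse system, and let $\mathcal W'\subset\mathcal W$ be open and nonempty. Then there are a finite group $G$ and a $\beta$-critical cubic which is joined by a path of nonsingular cubics to $f(z)+\sum_l\re w_l^3$, for some $f\in\mathcal W'$ and some additional complex variables $w_l$.
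\end{prop}

\begin{proof}
For a monomial $\mathsf m$ and $c\in\C$, let $[c\,\mathsf m]$ be $\re(c\,\mathsf m)$ divided by the tensor norm of $\re\mathsf m$. We write $\mu=z_{\mu,1}z_{\mu,2}z_{\mu,3}$ for $\mu\in\mathcal S$, where $z_{\mu,j}$ is the coordinate of index $i(\mu,j)$ or its conjugate. The symbol $\sum_{(\mu,j)\to i}$ denotes the sum over the pairs with $i(\mu,j)=i$.

\noindent{\bf Step 1. Normalization.} The space $\mathcal W$ contains $\sum\re z_i^3$, whose discriminant is not zero. So we can choose $f=\sum_\mu c_\mu[\mu]\in\mathcal W'$ nonsingular and with all $c_\mu\ne0$. After a rescaling $z_i\mapsto e^{t_i}z_i$ we may assume that
\begin{equation}\label{e:balanced}
\sum_{(\mu,j)\to i}c_\mu^2=\tfrac14\qquad\text{for every }i\in I .
\end{equation}
Indeed, it suffices to minimize $\sum_\mu c_\mu^2\exp(2\sum_jt_{i(\mu,j)})-\frac12\sum_it_i$, which is coercive because $\mathcal S$ contains the cubes. Consider the quadratic form on $\R^I$
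\begin{equation}\label{e:schur}
t\longmapsto\sum_\mu c_\mu^2\Big[7\Big(\sum_{j}t_{i(\mu,j)}\Big)^2-9\sum_jt_{i(\mu,j)}^2\Big].
\end{equation}
Its determinant is a polynomial in the $c_\mu^2$. It does not vanish identically on the affine space \eqref{e:balanced}, since the form is positive definite when only cubes are present. After a small perturbation of $f$, we may thus assume that \eqref{e:schur} is nondegenerate.

\noindent{\bf Step 2. Auxiliary variables and the group.} To each $\mu\in\mathcal S$ we attach an even number $N_\mu$ of copies of $\C^3$, which we call \emph{cells}. A cell has coordinates $w_j$, $j\in\mathbb Z/3$, and a sign $\chi$. If $\mu$ is a cube, half of its cells have $\chi=1$ and half have $\chi=-1$. Otherwise $\chi=0$. Let $\varpi=e^{2\pi\sqrt{-1}/9}$. We consider the cubics
\begin{equation}\label{e:ansatz}
p=\sum_\mu x_\mu[\mu]+\sum_\mu\ \sum_{\text{cells of }\mu}\ \sum_{j=1}^3\Big(a_{\mu j}\,[\varpi^{3\chi j}w_j^3]+[b_{\mu j}\,z_{\mu,j}\,w_j\bar w_{j+1}]\Big).
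\end{equation}
The coefficients $x_\mu$ and $a_{\mu j}$ are real, and so is $b_{\mu j}$ if $\mu$ is not a cube. If $\mu$ is a cube, then $a_{\mu j}$ and $b_{\mu j}\in\C$ do not depend on $j$, and $b_{\mu j}$ is replaced by its conjugate in the cells with $\chi=-1$.

Let $G$ be the finite group generated by the following maps:
\begin{itemize}
\item the diagonal unitary maps that fix all the monomials in \eqref{e:ansatz};
\item the permutations of cells with the same $\mu$ and $\chi$;
\item in each cell with $\chi\ne0$, the substitutions $w_j\mapsto\varpi^\chi w_{j+1}$ and $w_j\mapsto\bar w_{-j}$;
\item the conjugation of all coordinates, combined with an exchange of the cells of opposite sign.
\end{itemize}
We claim that $G$ has no fixed vector, that its invariant quadratic forms are combinations of the squared moduli of the coordinates, and that $\cV$ is the space of the cubics \eqref{e:ansatz}.

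Every diagonal symmetry of $\mathcal S$ extends to the cells, and each cell can be multiplied by $\varpi^3$ separately. So a monomial of degree at most $3$ that is invariant under the diagonal maps, and involves a cell, is up to conjugation of one of the types $w\bar w$, $zw\bar w$, $www$, within a single cell. The product $w_j\bar w_{j+1}$ transforms like $\bar z_{\mu,j}$. By (S1), the invariant monomials are then the squared moduli, those in \eqref{e:ansatz}, and $w_1w_2w_3$ in the cells with $\chi\ne0$, together with their conjugates. The cyclic substitution multiplies $w_1w_2w_3$ by $\varpi^{3\chi}$, so this monomial does not occur in $\cV$. The generators then impose exactly the stated relations on the coefficients, which proves the claim.

\noindent{\bf Step 3. The quartic functions.} For each complex coordinate $v$, let $\kappa_v$ be the sum of the squared moduli of the coefficients in \eqref{e:ansatz}, each counted as many times as $v$ occurs in its monomial. The matrix $\sum T_{iab}T_{jab}$ is invariant, so it is scalar on each coordinate line, where its trace is $\kappa_v/3$. Hence $\cA=\frac1{18}\sum\kappa_v^2$ and $|T|^2=\frac13\sum\kappa_v$. Up to a constant,
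$$
18(\cA+\beta\cB)-6|T|^2=\mathcal F:=\sum_v(\kappa_v-1)^2+18\beta\cB .
$$
By homogeneity, a nonzero nondegenerate critical point of $\mathcal F$ on $\cV$ is a multiple of a nondegenerate critical point of $\cA+\beta\cB$ on $\cV_1$.

To compute $\cB$, consider the edges of a labelling that carry a coordinate of a cell. They form a subgraph of the tetrahedron with degrees $0$, $2$ or $3$. If it is empty, these labellings contribute $0$ in total, by (S2). If it has a vertex of degree $3$, then it has two or four of them, and they carry cubes of the same coordinate. Four such vertices are impossible. With two, the other vertices would contain this coordinate twice, which does not happen in \eqref{e:ansatz}. There remain a triangle and a $4$-cycle, each within one cell. The $4$-cycles of a cell contribute a quartic polynomial in its $b_{\mu j}$. The triangles of a cell contribute a positive multiple of the scalar product of $\sum x_\mu[\mu]$ with $\operatorname{tr}\mathsf H(z)^3$, where $\mathsf H(z)$ is the Hermitian matrix of the form $\re\sum_jb_{\mu j}z_{\mu,j}w_j\bar w_{j+1}$. This trace is a positive multiple of $\re(b_{\mu1}b_{\mu2}b_{\mu3}\,\mu)$. So there are $\mathsf t_\mu>0$ and quartic forms $\mathsf r_\mu$, independent of the $N_\mu$, with
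$$
\cB=\sum_\mu N_\mu\Big(\mathsf t_\mu\,x_\mu\re(b_{\mu1}b_{\mu2}b_{\mu3})+\mathsf r_\mu(b_\mu)\Big).
$$

\noindent{\bf Step 4. The critical point.} Let $N\to\infty$, choose $N_\mu$ with $N_\mu/N\to\mathsf t_\mu^2c_\mu^4$, and set $y_{\mu j}=N_\mu^{1/2}b_{\mu j}$. The $a_{\mu j}$ enter $\mathcal F$ only through the $\kappa_v$ of the cells. Near $a_{\mu j}=1$ we use these $\kappa_v$ as coordinates instead. They decouple, and have a nondegenerate critical point at $\kappa_v=1$. What remains is
$$
\sum_{i\in I}(\kappa_i-1)^2+\delta\,\big(\mathcal G+o(1)\big),\qquad\kappa_i=\sum_{(\mu,j)\to i}\big(x_\mu^2+|y_{\mu j}|^2\big),\qquad\mathcal G=\sum_\mu\frac{x_\mu}{c_\mu^2}\re(y_{\mu1}y_{\mu2}y_{\mu3}),
$$
where $\delta=18\beta N^{-1/2}$, and $o(1)$ is a polynomial whose coefficients tend to zero. This function is $\delta$ times the critical value, in $\Lambda\in\R^I$, of $\mathcal L+o(1)-\frac\delta4|\Lambda|^2$, where $\mathcal L=\mathcal G-\sum_i\Lambda_i(\kappa_i-1)$. By the implicit function theorem, it suffices to find a nondegenerate critical point of $\mathcal L$.

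For each $\mu$ we write $x_\mu=c_\mu e^{u_0}$ and $y_{\mu j}=\sqrt3\,c_\mu e^{u_j+\sqrt{-1}\,\phi}$. Here $u_1=u_2=u_3$ if $\mu$ is a cube, and $\phi=0$ otherwise. Then
$$
\mathcal L=\sum_\mu c_\mu^2\Big[3\sqrt3\,e^{u_0+u_1+u_2+u_3}\cos3\phi-\sum_{j=1}^3\Lambda_{i(\mu,j)}\big(e^{2u_0}+3e^{2u_j}\big)\Big]+\sum_i\Lambda_i .
$$
By \eqref{e:balanced}, the point $u=0$, $\phi=0$, $\Lambda_i=\sqrt3/2$ is critical. In the Hessian, the variables $\phi$ decouple and are nondegenerate. The block of $u=(u_0,\dots,u_3)$ is $3\sqrt3\,c_\mu^2\,\mathsf M$, where $\mathsf M$ is the matrix of the form $(\sum u_j)^2-2|u|^2$, and $\mathsf M^{-1}=\frac14\mathsf M$. A variation $t$ of $\Lambda$ couples to $u$ through the vector $-2c_\mu^2\,\mathsf v$, where
$$
\mathsf v=(t_1+t_2+t_3,\,3t_1,\,3t_2,\,3t_3),\qquad t_j=t_{i(\mu,j)} .
$$
For a cube, $\mathsf v$ lies in the subspace $\{u_1=u_2=u_3\}$, which is invariant under $\mathsf M$. Since $\mathsf v\cdot\mathsf M\mathsf v=14(\sum t_j)^2-18\sum t_j^2$, the Schur complement is a nonzero multiple of \eqref{e:schur}. So the critical point is nondegenerate.

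\noindent{\bf Step 5. Nonsingularity.} For large $N$ we have found a nondegenerate critical point with $x_\mu\to c_\mu$, $a_{\mu j}\to1$ and $|b_{\mu j}|\le CN^{-1/2}$, where now $C$ depends on $f$. Consider any cubic on the segment from this point to $(x,a,b)=(c,1,0)$, and a point $(z,w)$ where its gradient vanishes. The equations of a cell give $|w|\le CN^{-1/2}|z|$ in that cell. The equations for $z$ then give
$$
|z|^2\le C\,\Big|\nabla\sum x_\mu[\mu]\Big|\le CN\cdot N^{-3/2}|z|^2 .
$$
For large $N$ this forces $z=0$, and then $w=0$. Finally, we rotate the coordinates $w_j$ and undo the rescaling of Step 1.
\end{proof}

\subsection{Conclusion of the proof}
If $f$ and $f'$ are cubics in different variables, the join $Z(f)*Z(f')$ is a homotopy retract of $Z(f+f')$. Indeed, it is contained in $Z(f+f')$. A left homotopy inverse sends $(z,z')$ to the point of the segment from $z/|z|$ to $z'/|z'|$ with weights proportional to the negative parts of $f(z)$ and $f'(z')$.

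We apply Proposition \ref{p:top} to $K\vee S^1$, and then Proposition \ref{p:critical} with $\beta=\beta_0$ or $\beta=1$. This gives a $\beta$-critical cubic $p_*$ on some $\R^m$. The set $Z(\re w^3)$ consists of three arcs, so it retracts onto $S^0$. Hence $\mathrm S^j(K\vee S^1)$ is a homotopy retract of $Z(p_*)$ for some $j$, and so are $\mathrm S^jK$ and $S^{j+1}$. Taking joins, we see that $\mathrm S^rK$, with $r=j+(n-1)(j+2)$, is a homotopy retract of $Z(p_*(z_1)+\dots+p_*(z_n))$. This set is the interior of the smooth domain $Z_n$, and Theorem \ref{t:cubic} gives the required cones.

By the Mayer-Vietoris sequence, the reduced homology of a smooth domain of the sphere is a direct summand of the homology of its boundary. This gives the statements on homology.\qed

\appendix

\section{Proof of Lemma \ref{l:formal}}\label{a:formal}
Along a trajectory $M(t)$, $t\ge0$, the field $D$ becomes $\de_t$, and $a=a(t)$ is a positive quadratic polynomial. The problems become parabolic, and are to be solved from $t=\infty$ down to $t=0$. We solve them uniquely in a class that is invariant under time translations and under the dilations $(x,t)\mapsto(\lambda^3x,\lambda^2t)$, with smooth dependence on $(M,p)$. The values at $t=0$ are then the required functions of $(x,M)$.

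We write $g=O_{j,N}(t^\mu)$ if the functions $\theta^{-\mu}(1+x)^{-N}g(\theta^{3/2}x,\theta t-1)$, $\theta\ge1$, are bounded in the parabolic H\"older space of order $j+\frac12$ on $[0,\infty)\times[1,2]$. On the time interval $[T,\infty)$ we take only $\theta\ge1+T$. We omit $N$ for functions of $t$. We say that $g$ has an \emph{expansion of degree $h$} if there are tempered functions $g_\ell$, $\ell\in\{0,2,3,4,\dots\}$, such that for every $k$ and some $N=N(k)$
$$
g-\sum_{\ell<k}t^{(h-\ell)/2}g_\ell(t^{-3/2}x)=O_{2,N}\big(t^{(h-k)/2}\big)\qquad\text{for }t\ge1 .
$$
If $g$ is admissible of degree $h$, then $g(x,M(t))=t^{h/2}g\big(t^{-3/2}x,e^D(t^{-1/2}\cdot M)\big)$. By Taylor's formula it has such an expansion, and $g_\ell$ is a polynomial of weight $\ell$ in $M$. There is no variable of weight $1$. So the index $\ell=1$ is indeed absent, and $g_3$ is a linear function of the variables $M_q$, $q\in p^\perp$.

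\subsection{The linear problem with rapidly decaying data}\label{ss:decay}
Let $(V_0,\sigma_0)$ solve problem (i) for $t\ge T$, with $\sigma_0=O_2(t^{3/2})$ and $\de_xV_0=O_{2,N_0}(t^{-1})$. Let $\cP=\de_t+\frac a2\de_x^2-\sigma_0'\de_x$, so that $\cP V_0=\cP\de_xV_0=0$. The substitution $R=V-\sigma\de_xV_0$, for which $\sigma=-a^{1/2}R|_{x=0}$, turns problem (ii) with $q=0$ into
\begin{equation}\label{e:robin}
\cP R=f,\qquad(\de_xR-\mathsf cR)|_{x=0}=h,\qquad\text{where }\ \mathsf c=a^{1/2}\de_x^2V_0|_{x=0}=O_1(t^{-3/2}).
\end{equation}
We claim that there is $K_0$ with the following property. For all $K>K_0$ and $N\ge2$, and all data $f=O_{0,N}(t^{-K-1})$ and $h=O_1(t^{-K-3/2})$, problem \eqref{e:robin} has a unique solution $R=O_{2,N}(t^{-K})$, which is bounded in terms of the data.

Let $y=x(1+t)^{-3/2}$, $w_N=1+e^{-Ay}+\delta_Ny^N$ and $\bar R=(1+t)^{-K}w_N(y)$. Then
$$
\cP\bar R=(1+t)^{-K-1}\big(-Kw_N-\tfrac32yw_N'+O(1)w_N''+O(1)w_N'\big).
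$$
Applied to $y^N$, the last three terms are bounded above by a constant $C_N$. We choose $A$ large, then $\delta_N=1/C_N$, and then $K_0$ large depending on $A$ but not on $N$. This gives
$$
\cP\bar R\le-(1+t)^{-K-1}w_N,\qquad(\de_x\bar R-\mathsf c\bar R)|_{x=0}\le-(1+t)^{-K-3/2}.
$$
We cut off the data near a large time $T'$, solve backwards from $R(\cdot,T')=0$, and let $T'\to\infty$. The maximum principle gives $|R|\le C\bar R$, and the local Schauder estimates \cite{Li} give the claimed bound. Uniqueness follows by comparison with small multiples of $(1+t)^{-K'}w_{N+1}$, where $K_0<K'<K$.

\subsection{Proof of (i)}
For $a=3t^2$ there is the self-similar solution $V_0=t^{1/2}\Phi(\xi+t^{-3/2}x)$, $\sigma_0=\xi t^{3/2}$. For this solution, the two operators in \eqref{e:robin} act on $t^{(1-\ell)/2}R(\xi+t^{-3/2}x)$ as $\frac12L_\ell$ and $\mathsf b$, up to powers of $t$. By Lemma \ref{l:ode} (i), the pair $(L_\ell,\mathsf b)$ is invertible on tempered functions for $\ell\ne1,3$. So, for general $a$, there is a unique formal solution with this leading term and with only even indices $\ell$. Its coefficients are polynomials in the coefficients of $a$.

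We truncate the series at a high order, and look for remainders $W=O_{2,N}(t^{-K})$ and $\varsigma=O_2(t^{1-K})$ on $[T,\infty)$. Their equation consists of the linearization at the self-similar solution, linear terms of relative size $O(1/T)$, and the quadratic term $\varsigma'\de_xW$. By Subsection \ref{ss:decay} and the contraction principle, for large $T$ it has a unique solution in a given ball. By uniqueness, the resulting solution $(V_0,\sigma_0)$ does not depend on the truncation for large $t$, so it has full expansions.

We now continue the solution down to $t=0$. The function $v=\de_xV_0$ solves the Stefan problem
$$
\cP v=0,\qquad v|_{x=0}=a^{-1/2},\qquad\sigma_0'=\tfrac12a^{3/2}\de_xv|_{x=0},
$$
and $v=O_{2,N}(t^{-1})$ by the Schauder estimates. For small $\delta$, the function $(1+t)^{-1/2}(1+\delta y^{N+1})$ is a supersolution. Comparison with its small multiples shows that $0<v\le\max a^{-1/2}$. The Stefan problem is semilinear. By the contraction principle it is uniquely solvable backwards in time in the space of functions with bounded $C^1$ norm, as long as this norm stays bounded. Since $\cP\de_xv=0$, it suffices to bound $\de_xv$ at $x=0$.

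The function $V_0=\int_0^xv$ still solves $\cP V_0=0$. Let $\lambda=V_0(1,T)$, and choose $c>0$ such that $v\ge c(\lambda-V_0)$ at $t=T$ and at $x=0$. By the maximum principle this inequality persists, so $v\ge c\lambda/2$ in the bounded region $\{V_0\le\lambda/2\}$. In this region $\cP(\lambda V_0-V_0^2)=-av^2$ is bounded above by a negative constant. Comparison gives $|v-a^{-1/2}|\le C(\lambda V_0-V_0^2)$ there, which bounds $\de_xv$ at $x=0$. So the solution exists for all $t\ge0$. It is the only solution with the given expansions.

We write nearby solutions as the truncated series, cut off for $t\le1$, plus a remainder. By Subsection \ref{ss:decay} on $[0,\infty)$ and the implicit function theorem, the remainder is a smooth function of $(M,p)$ with values in the weighted spaces. Higher derivatives in $x$ are obtained from the equation. So $V_0$ and $\sigma_0$ are admissible.

Finally, write $a(t)=3(t+\tau)^2+\varrho$. The function $U=V_0(s-\sigma_0,M)$ depends on $M$ only through $(\tau,\varrho)$, and solves $\de_\tau U+\frac12(3\tau^2+\varrho)\de_s^2U=0$. We have
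$$
\tau=1+\tfrac16\av{\Gamma_1},\qquad\varrho=\av{\Gamma_2}-\tfrac1{12}\av{\Gamma_1}^2 .
$$
For $\varrho=0$, uniqueness gives $U=\tau^{1/2}\Phi(\tau^{-3/2}s)$. So $\sigma_0(M^*)=\xi$ and $R_1=\frac16(\frac12\Phi-\frac32s\Phi')=-\frac14\Phi''$. By homogeneity, $\de_\varrho U=\tau^{-3/2}R_2(\tau^{-3/2}s)$ at $\varrho=0$. Differentiating the problem in $\varrho$ gives $L_4R_2=-\Phi''$ and $\mathsf bR_2=-\frac16\Phi'(\xi)$. The formula for $R_2$ follows, since $L_4\Phi''=2\Phi''$, $\mathsf b\Phi''=\frac23\Phi'(\xi)$ and $\mathsf b\Psi_4=-1$.

\subsection{Proof of (ii) and (iii)}
We solve \eqref{e:robin}, with $h+a^{-5/4}M_q$ in place of $h$, first by a formal series $\sum_{\ell\ne1}t^{(1-\ell)/2}R^{(\ell)}(\xi+t^{-3/2}x)$. At each order, $L_\ell R^{(\ell)}$ and $\mathsf bR^{(\ell)}$ are prescribed. This determines $R^{(\ell)}$ for $\ell\ne3$.

The coefficients of \eqref{e:robin} have only even indices, so the data at order $3$ are just $f_3$ and $h_3+3^{-5/4}M_q$. They are linear in the variables of weight $3$. By Lemma \ref{l:ode} (i), all tempered solutions of the differential equation for $R^{(3)}$ have the same value of $\mathsf b$. So there is exactly one $q\in p^\perp$ for which the boundary condition holds for all $M$. We then fix $R^{(3)}$ by the condition $R^{(3)}(\xi)=0$. This condition is invariant under dilations. It is invariant under time translations because the index $\ell=1$ is absent.

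By Subsection \ref{ss:decay}, there is a unique solution with this expansion. For each $k$, the error of the truncated series is a $C^k$ function of $(M,p)$ with values in the weighted spaces, if $N$ is large. So the same holds for the solution, and (ii) follows.

For (iii), we integrate the expansion of $f+a^{-1/2}M_q$ term by term, and integrate the remainder from $t=\infty$. The only term that would produce a logarithm is $t^{-1}(f_3+3^{-1/2}M_q)$, and we choose $q$ so that it vanishes. The result is the unique primitive whose expansion has no constant term. As before, this normalization is invariant.\qed

\section{Schauder estimates with polynomial constants}\label{a:schauder}
We prove \eqref{e:schauder} by following the dependence on the dimension in the usual proof. Let $k\le d$, $w\in C^{2,1/2}(\R^k)$ and $f=(1-\Delta)w$, so that $w=\int_0^\infty e^{-t}e^{t\Delta}f\,dt$. Differentiating the Gaussian kernel gives
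$$
|\de^\alpha e^{t\Delta}f|\le Ck\,t^{1/4-|\alpha|/2}\,[f]_{1/2}\qquad\text{for }1\le|\alpha|\le3 .
$$
We estimate $\de_{ij}w(x)-\de_{ij}w(y)$ by splitting the integral at $t=|x-y|^2$, and obtain $\|w\|_{C^{2,1/2}}\le n^C\|f\|_{C^{0,1/2}}$.

In the half-space $\{x_k>0\}$, with Neumann datum $h$, we subtract the function $x_k\,(e^{x_k^2\Delta'}h)(x')$, cut off in $x_k$. Its second derivatives are Gaussian averages of $\nabla h$ against polynomials of bounded degree. So its $C^{2,1/2}$ norm is at most $n^C\|h\|_{C^{1,1/2}}$. Even reflection then reduces the Neumann problem to the previous case.

By \eqref{e:slow} and Subsection \ref{ss:collar}, the set $\overline\Omega$ is covered by normal charts and by Fermi charts at the boundary, of radius $n^{-C}$. In these charts the metric is Euclidean at the center, and its coefficients and $H$ have $C^2$ norm at most $n^C$. We freeze the coefficients on balls of radius $n^{-C'}$, with $C'$ large, and use cut-off functions at that scale. The weight $\omega$ varies by a bounded factor on each ball, by \eqref{e:weight}. We take the supremum over the balls, so their number plays no role. This gives
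$$
\|v\|_{(2)}\le\tfrac14\|v\|_{(2)}+n^C\Big(\|Lv\|_{(0)}+\|\de_\nu v-Hv\|_{(1)}+\sum_{i\le2}\sup\frac{|\nabla_S^iv|}\omega\Big).
$$
The interpolation inequalities are proved along line segments, so their constants are also polynomial in $n$. They bound the terms with $i=1,2$ by $\frac14\|v\|_{(2)}+n^C\sup|v/\omega|$, and \eqref{e:schauder} follows. The same proof, without the boundary, applies to $\Delta_\Sigma+W$ on $\Sigma$.\qed

\end{document}
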